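\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm,mathrsfs,bbm,enumitem,tikz-cd}
\usepackage[colorlinks]{hyperref}

\newtheorem*{mainthm}{Main Theorem}
\newtheorem{alphThm}{Theorem}
\renewcommand{\thealphThm}{\Alph{alphThm}}
\newtheorem{thm}[subsubsection]{Theorem}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{lem}[subsubsection]{Lemma}
\newtheorem{cor}[subsubsection]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[subsubsection]{Definition}
\newtheorem{cons}[subsubsection]{Construction}
\newtheorem{recollect}[subsubsection]{Recollections}
\newtheorem{rmk}[subsubsection]{Remark}
\newtheorem{example}[subsubsection]{Example}

\newcommand{\T}{\mathscr{T}}
\newcommand{\Orb}{\mathcal{O}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Exc}{\mathrm{Exc}}
\newcommand{\Epi}{\mathrm{Epi}}
\newcommand{\Fin}{\mathrm{Fin}}
\newcommand{\Pt}{\mathrm{Pt}}
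\newcommand{\st}{\mathrm{st}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\unit}{\mathbbm{1}}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Adm}{Adm}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\map}{map}
\DeclareMathOperator{\Fun}{Fun}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\type}{type}
\DeclareMathOperator*{\colim}{colim}

\title{Gluing Goodwillie calculus from finite groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the category of $d$--excisive endofunctors of spectra is a limit of categories of genuine equivariant spectra. For functors with bounded below derivatives, only elementary abelian groups are needed. The same holds for spectral Mackey functors on any inductive orbital category with a final object. For orbit categories, this extends the Nikolaus--Scholze description of bounded below genuine spectra from cyclic $p$--groups to all finite groups.

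The method is to attach one stratum at a time along a square of symmetric monoidal categories. With it we compute the Picard groups of all these categories. In particular, we determine the dimension functions of invertible $G$--spectra for every finite group $G$, and the invertible $d$--excisive functors for every $d$. We also classify thick tensor ideals, and decide in which degrees the Segal conjecture in calculus holds.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Polynomial endofunctors of spectra behave much like equivariant spectra. Glasman \cite{GlaMackey} and Barthel--Hilman--Konovalov \cite{BHK} explained why. The category $\Exc_d$ of reduced $d$--excisive functors $\Sp^\omega\to\Sp$ is the category of spectral Mackey functors on $\Epi_d$, the category of nonempty sets with at most $d$ elements and surjections. By \cite[Thm.~C]{BHK}, this identification is symmetric monoidal. Genuine $G$--spectra are the Mackey functors on the orbit category $\Orb_G$. So both theories have the form $\Sp_\T:=\mathrm{Mack}(\T;\Sp)$ for an inductive orbital category $\T$.

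This gives a dictionary between the two subjects, but $\Epi_d$ is not an orbit category when $d>2$. The dictionary therefore carries questions from one side to the other without carrying their answers.

We show that the analogy comes from actual functors, and that these functors lose no information. If a finite group $K$ acts on an object $u\in\T$, then $\Hom(u,-)$ induces a symmetric monoidal functor $\Phi^{u,K}\colon\Sp_\T\to\Sp_K$.

\begin{mainthm}
Let $\T$ be an inductive orbital category with a final object.
\begin{enumerate}
\item The functors $\Phi^{u,K}$ induce a symmetric monoidal equivalence
\[\Sp_\T\simeq\lim_{(K,u)}\Sp_K.\]
For bounded below objects, and for compact objects, it suffices to let $K$ range over elementary abelian groups.
\item There is a split exact sequence
\[0\to\Pic(A(\T))\to\Pic(\Sp_\T)\xrightarrow{\ \dim\ }\Adm(\T)\to0.\]
Here $A(\T)$ is the Burnside ring, and $\Adm(\T)$ is the lattice of integer valued functions on $\T$ satisfying conditions \textup{(P1)--(P4)} below.
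\end{enumerate}
\end{mainthm}

In the two motivating examples, the theorem says the following.
\begin{itemize}
\item (Derivatives) A polynomial functor $F$ has a genuine derivative $\partial_SF\in\Sp_K$ for each finite $K$--set $S$, with $\Phi^H\partial_SF\simeq\partial_{S/H}F$. Coherent systems of such spectra classify polynomial functors. This is a multiplicative classification by derivatives, complementary to the one by cross--effects in \cite{BHK} and to the comonadic one of Arone--Ching \cite{AC}.
\item (Finite groups) A bounded below genuine $G$--spectrum is the same as a coherent family of genuine spectra for the elementary abelian subquotients of $G$. For $G=C_{p^n}$ this is a form of the description of Nikolaus--Scholze \cite[\S II.4]{NS}.
\item (Homotopy representations) We obtain $\Pic(\Sp_G)$ for every finite group $G$. Its rank and torsion subgroup go back to tom Dieck--Petrie \cite{tDP} and Fausk--Lewis--May \cite{FLM}. The lattice of dimension functions was known for nilpotent groups \cite{DH,tD}. Bauer \cite{Bauer} found further congruences, and Krause \cite{Krause} settled the case of $A_5$. To our knowledge, there was no answer for general $G$.
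\end{itemize}

Some precedents for (1) should be mentioned. Mackey functors were expressed as lax limits of Borel equivariant strata by Glasman \cite{GlaStrat}, and a general theory is developed by Ayala--Mazel-Gee--Rozenblyum \cite{AMR}. Our limit is an ordinary limit along symmetric monoidal functors, so it passes to dualisable and to invertible objects. Reductions to elementary abelian subquotients occur in Carlsson's proof of the Segal conjecture \cite{Carlsson}, in Yuan's work on the Frobenius \cite{Yuan}, and in Balmer--Gallauer's computation of the spectrum of permutation modules \cite{BG}.

\medskip
\noindent\textbf{Outline of approach.}
We remove a minimal object from $\T$ and show that it is attached exactly as the free orbit is attached to the orbit category of its automorphism group. Iterating this gives the limit formula. A form of the Tate orbit lemma valid for all finite groups then cuts the limit down to elementary abelian groups. The same attaching square reduces (2) to an extension problem in a stable module category, as in Krause's method \cite{Krause}. We solve that problem in general: the Green correspondence turns the obstruction into a character of a Sylow normaliser, and the localisation theorem computes this character.

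\medskip
\noindent\textbf{Gluing.}
Call $u\in\T$ \emph{minimal} if every map into it is invertible. Write $\T'$ for the complement of $u$, and $\Sp_G'$ for the quotient of $\Sp_G$ by the free $G$--spectra.

\begin{alphThm}[Theorem \ref{thm:square}]
If $u$ is minimal and $G=\Aut(u)$, then $\Sp_\T\simeq\Sp_{\T'}\times_{\Sp_G'}\Sp_G$. In particular,
\[\Exc_d\simeq\Exc_{d-1}\times_{\Sp_{\Sigma_d}'}\Sp_{\Sigma_d}.\]
\end{alphThm}

\noindent\textbf{Invertible objects.}
The geometric fixed points of an invertible $X\in\Sp_\T$ are spheres, say $\Phi^uX\simeq S^{n(u)}$, and $n=\dim X$ is its \emph{dimension function}. We will see that quotients $u/H$ by finite groups always exist in $\T$. For any function $n$ from isomorphism classes of objects to $\Z$, put
\[w_u(g):=(-1)^{n(u)-n(u/\langle g\rangle)}\qquad(g\in\Aut(u)).\]
We call $n$ \emph{admissible} if the following hold for every $u\in\T$.
\begin{enumerate}[label=(P\arabic*)]
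\item The function $w_u\colon\Aut(u)\to\{\pm1\}$ is a homomorphism.
\item If $p$ is a prime and $C_p\times C_p\cong V\le\Aut(u)$, then
\[n(u)-n(u/V)=\sum_{C\le V,\ |C|=p}\big(n(u/C)-n(u/V)\big).\]
\item If $Z$ is the centre of a subgroup $Q_8\le\Aut(u)$, then $4$ divides $n(u)-n(u/Z)$.
\item Let $p$ be odd and let $1\ne V\le\Aut(u)$ be an elementary abelian $p$--subgroup. Choose a linear form $x_U\in V^*$ with kernel $U$ for each hyperplane $U\subset V$. Then each $g$ in the normaliser of $V$ multiplies
\[e_V:=\prod_Ux_U^{(n(u/U)-n(u/V))/2}\in\operatorname{Frac}\operatorname{Sym}_{\F_p}(V^*)\]
by the sign $w_u(g)\,w_{u/V}(g)$.
\end{enumerate}
The exponents in (P4) are integers by (P1). For $\T=\Orb_G$ and $u=G/H$, the group $\Aut(u)$ is the Weyl group of $H$, and $u/(L/H)=G/L$.

\begin{alphThm}[Theorem \ref{thm:pic}]
A function is the dimension function of an invertible object of $\Sp_\T$ if and only if it is admissible.
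\end{alphThm}

In calculus these conditions are very restrictive. The Picard group of $\Exc_d$ is also the subject of work in progress by Nielsen, as reported in \cite{BHK}.

\begin{alphThm}[Corollary \ref{cor:picexc}]
For $d\le3$ we have $\Pic(\Exc_d)\cong\Z^d$. For $d\ge4$ it is the sum of $\Z^2$ and a finite group of order $\prod_{k=3}^d\frac12\varphi(k!)$, where $\varphi$ is Euler's function.
\end{alphThm}

\noindent\textbf{Two further applications.}
The thick tensor ideals of compact $G$--spectra were recently classified for all finite groups \cite{BHLM,OpenAI}. Gluing transports that result to every $\T$. For a compact $p$--local object $X$, let $\type X$ be the function $u\mapsto\type\Phi^uX\in\mathbb N\cup\{\infty\}$.

\begin{alphThm}[Theorem \ref{thm:thick}]
Compact $p$--local objects of $\Sp_\T$ generate the same thick tensor ideal if and only if they have the same type function. A function $f$ is a type function if and only if $f(u)\le f(u/C)+1$ for every cyclic $p$--subgroup $C\le\Aut(u)$.
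\end{alphThm}

For $\T=\Epi_d$ this recovers the theorem of Arone--Barthel--Heard--Sanders \cite{ABHS}. It also covers the subdiagonal functors of \cite{BHK}.

Finally, \cite[Thm.~E]{BHK} shows that the Segal map
\begin{equation}\label{eq:segal}
P_d\Sigma^\infty\Omega^\infty(-)^\wedge_{I(d)}\longrightarrow\big((-)^{\otimes d}\big)^{h\Sigma_d}
\end{equation}
is a $p$--adic equivalence when $d=p$, and its authors ask about other degrees. A short direct argument shows that their result is the last of its kind.

\begin{alphThm}[Proposition \ref{prop:segal}]
The map \eqref{eq:segal} is a $p$--adic equivalence if and only if $d\le p$.
\end{alphThm}

\subsection{Organisation}
Part \ref{part:gluing} proves the first half of the Main Theorem. We construct the gluing square in \S\ref{sec:points} and deduce the limit formulas in \S\ref{sec:descent}. Part \ref{part:applied} proves the second half in \S\ref{sec:pic} and gives the applications in \S\ref{sec:apps}. Categories are $\infty$--categories unless we say otherwise.

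\part{Gluing}\label{part:gluing}

\section{Points of orbital categories}\label{sec:points}

\subsection{Recollections}

\begin{defn}
A \emph{base} is an inductive orbital category which is empty or has a final object. Thus it is equivalent to a finite $1$--category, its endomorphisms are invertible, and its finite coproduct completion $\Fin_\T$ has finite limits.

A functor $\Fin_\T\to\Fin_{\mathscr U}$ is \emph{exact} if it preserves finite limits and finite coproducts. Bases, exact functors and natural isomorphisms form a $(2,1)$--category $\mathrm{Base}$.
\end{defn}

The examples to keep in mind are $\Orb_G$, for which $\Fin_\T$ is the category $\Fin_G$ of finite $G$--sets, together with $\Epi_d$ and its slices. The following facts can be found in \cite[\S\S4.1--4.3, \S5.4]{BHK}.

\begin{recollect}[Mackey functors]\label{rec:mackey}
Let $\Sp_\T$ be the category of additive spectral presheaves on the span category of $\Fin_\T$, with the Day convolution. The representables $\Sph[x]$ are self--dual compact generators, so compact and dualisable objects agree. The spectrum $\map(\Sph[x],\Sph[y])$ is the group completion of the groupoid of spans from $x$ to $y$. In particular, $A(\T):=[\unit,\unit]$ is the Grothendieck ring of $\Fin_\T$.

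By left Kan extension, exact functors induce symmetric monoidal left adjoints, functorially on $\mathrm{Base}$. The exact functor $\Hom(u,-)\colon\Fin_\T\to\Fin$ induces the geometric fixed points $\Phi^u\colon\Sp_\T\to\Sp$. This agrees with the definition in \cite{BHK}, where one first passes to $\T_{/u}$ and then discards the nonfinal objects.

The functors $\Phi^u$ are jointly conservative, and $X$ is connective if and only if every $\Phi^uX$ is. In particular, a compact object is invertible if and only if its geometric fixed points are spheres. We write $\Sp_\T^+$ for the subcategory of bounded below objects.
\end{recollect}

\begin{recollect}[Removing a minimal object]\label{rec:minimal}
Every nonempty base has a minimal object $u$. Let $\T'$ be the full subcategory of objects not isomorphic to $u$. Discarding the summands isomorphic to $u$ defines a right adjoint $q\colon\Fin_\T\to\Fin_{\T'}$ to the inclusion. Hence $\T'$ is a base and $q$ is exact.

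The induced functor $\Sp_\T\to\Sp_{\T'}$ is the Verdier quotient by the localising subcategory generated by $\Sph[u]$, which is a tensor ideal. We write $E\to\unit\to\widetilde E$ for the associated cofibre sequence of idempotents, and identify $\Sp_{\T'}$ with $\widetilde E\otimes\Sp_\T$. For $\T=\Orb_G$ the sequence is $EG_+\to\unit\to\widetilde{EG}$, and we write $\Sp'_G$ for $\Sp_{\Orb_G'}$.
\end{recollect}

\subsection{Points and quotients}

\begin{lem}\label{lem:points}
Let $K$ be a finite group. The assignment $u\mapsto\Hom(u,-)$ identifies the groupoid $\Fun(BK,\T^\simeq)$ of objects with $K$--action with the groupoid of exact functors $\Fin_\T\to\Fin_K$.
\end{lem}

\begin{proof}
Since $\Fin_K=\Fun(BK,\Fin)$, it suffices by the Yoneda lemma to show that each exact functor $\phi\colon\Fin_\T\to\Fin$ is corepresented by an object of $\T$.

Let $J$ be the category of pairs $(v,a)$ with $v\in\T$ and $a\in\phi(v)$. It is equivalent to a finite category, so $y=\lim_{(v,a)\in J}v$ exists in $\Fin_\T$. The elements $a$ define an element of $\phi(y)$, which lies in the image of a single summand of $y$. This gives an object $z\in J$ with a cone $(c_j\colon z\to j)$ over the identity functor.

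For every $f\colon z\to j$ we have $fc_z=c_j$. So $c_z$ is idempotent, and being invertible it is the identity. Then $f=c_j$, which shows that $z$ is initial. Its underlying object corepresents $\phi$.
\end{proof}

\begin{cons}\label{cons:quotients}
Let $K$ act on $u\in\T$. The exact functor $\Hom(u,-)\colon\Fin_\T\to\Fin_K$ induces
\[\Phi^{u,K}\colon\Sp_\T\longrightarrow\Sp_K.\]
For $H\le K$, the functor $\Hom(u,-)^H$ is exact. By Lemma \ref{lem:points} it is corepresented by an object $u/H\in\T$, on which $N_K(H)/H$ acts. By construction,
\begin{equation}\label{eq:phi}
\Phi^H\circ\Phi^{u,K}\simeq\Phi^{u/H},
\end{equation}
and $(u/H)/(L/H)\cong u/L$ whenever $H\trianglelefteq L\le K$. Quotients of objects of $\T'$ are the same whether formed in $\T'$ or in $\T$.
\end{cons}

\subsection{The gluing square}

Let $u\in\T$ be minimal and let $G=\Aut(u)$. The functor $\Hom(u,-)$ sends $u$ to a free $G$--set. It therefore descends to an exact functor $\Fin_{\T'}\to\Fin_{\Orb_G'}$, which sends $x$ to the nonfree part of $\Hom(u,x)$. This gives a commuting square in $\mathrm{Base}$.

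\begin{thm}\label{thm:square}
The induced square of symmetric monoidal categories
\[
\begin{tikzcd}
\Sp_\T\rar["\Phi^{u,G}"]\dar&\Sp_G\dar\\
\Sp_{\T'}\rar&\Sp_G'
\end{tikzcd}
\]
is a pullback. So are its restrictions to $p$--local, to bounded below, and to compact objects.
\end{thm}

\begin{proof}
Write $L=\Phi^{u,G}$. Since $L\Sph[u]\simeq G_+$, the object $LE$ is free and $L\widetilde E\otimes G_+\simeq0$. Hence $LE\simeq EG_+$ and $L\widetilde E\simeq\widetilde{EG}$.

We claim that
\begin{equation}\label{eq:ff}
\map(X,Z)\xrightarrow{\ \simeq\ }\map(LX,LZ)\qquad\text{for }X\in\Sp_\T,\ Z\in E\otimes\Sp_\T.
\end{equation}
Both sides send colimits in $X$ to limits, so we may take $X=\Sph[x]$. Both sides then preserve colimits in $Z$, so we may take $Z=\Sph[u]$. As $u$ is minimal, a span from $x$ to $u$ is the same as a finite set over $\Hom(u,x)$. A span of $G$--sets from $\Hom(u,x)$ to $G$ has the same description, and $L$ respects these identifications. This proves the claim.

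Now take $Z=E\otimes Y$. Then \eqref{eq:ff} is the map between the vertical fibres in the square of mapping spectra from $X$ to $Y$. So the functor from $\Sp_\T$ to the pullback is fully faithful, and its image is closed under extensions.

An object $(A,B)$ of the pullback, with $A\in\Sp_G$ and $B\in\Sp_{\T'}$, sits in a cofibre sequence
\[(EG_+\otimes A,0)\to(A,B)\to(\widetilde{EG}\otimes A,B).\]
The last term is the image of $B\in\widetilde E\otimes\Sp_\T$. The first term is in the image because, by \eqref{eq:ff}, $L$ restricts to an equivalence from $E\otimes\Sp_\T$ onto the free $G$--spectra. So the square is a pullback.

Being $p$--local and being bounded below are detected by geometric fixed points. Dualisability in a limit of symmetric monoidal categories is detected componentwise. This gives the last sentence.
\end{proof}

\section{Descent}\label{sec:descent}

\subsection{The functor of points}

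Elementary abelian groups are taken at all primes, and include the trivial group. We treat two cases together:
\begin{enumerate}[label=(\Roman*)]
\item $\mathcal G$ is the class of all finite groups, and $\mathcal C(\T)=\Sp_\T$;
\item $\mathcal G$ is the class of elementary abelian groups, and $\mathcal C(\T)=\Sp^+_\T$.
\end{enumerate}

\begin{cons}
Regard $\mathcal G$ as the full subcategory of $\mathrm{Base}$ on the orbit categories $\Orb_K$ with $K\in\mathcal G$. By Lemma \ref{lem:points}, a morphism from $K$ to $K'$ is given by a subgroup $H\le K$ and a homomorphism $K'\to N_K(H)/H$. It acts on genuine spectra by $\Phi^H$ followed by restriction.

A base $\T$ defines a functor
\[\Pt(\T)\colon\mathcal G\to\mathcal S,\qquad K\mapsto\Map_{\mathrm{Base}}(\T,\Orb_K)\simeq\Fun(BK,\T^\simeq).\]
For any functor $Z\colon\mathcal G\to\mathcal S$, let
\[Q(Z):=\lim_{(K,\,z\in Z(K))}\mathcal C(\Orb_K)\]
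be the limit over its category of elements. This is a limit weighted by $Z$, so $Q$ sends colimits to limits. There is a natural symmetric monoidal functor $\mathcal C(\T)\to Q(\Pt(\T))$. We call $\T$ \emph{good} if this functor is an equivalence.
\end{cons}

The empty base is good. So is $\Orb_K$ for $K\in\mathcal G$, by the Yoneda lemma.

\begin{lem}\label{lem:step}
Let $u\in\T$ be minimal, with $G=\Aut(u)$. If $\T'$, $\Orb_G$ and $\Orb_G'$ are good, then so is $\T$.
\end{lem}

\begin{proof}
We have $\T^\simeq=(\T')^\simeq\sqcup BG$ and $\Orb_G^\simeq=(\Orb_G')^\simeq\sqcup BG$. The map $G/H\mapsto u/H$ respects these decompositions and is an equivalence on $BG$. Since $BK$ is connected, $\Pt(\T)$ is the pushout of
\[\Pt(\T')\leftarrow\Pt(\Orb_G')\to\Pt(\Orb_G).\]
Apply $Q$ and compare with Theorem \ref{thm:square}.
\end{proof}

\subsection{Elementary abelian groups}

Let $\E$ be the family of elementary abelian subgroups of a finite group $G$. A $G$--spectrum $X$ is \emph{$\E$--complete} if $X\to F(E\E_+,X)$ is an equivalence. Such spectra are closed under limits and extensions.

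We use the theorem of Quillen and Carlson \cite{Carlson} in the form given by Mathew--Naumann--Noel \cite{MNN}: the Borel spectrum $F(EG_+,\Z)$ lies in the thick tensor ideal generated by the orbits $G/V_+$ with $V\in\E$. It follows that every module over it is $\E$--complete. The idea of the next lemma goes back to \cite{Carlsson}.

\begin{lem}\label{lem:tate}
If $Y\in\Sp^{BG}$ is bounded below, then the free $G$--spectrum $EG_+\otimes Y$ is $\E$--complete.
\end{lem}

\begin{proof}
We have $EG_+\otimes Y\simeq\lim_kEG_+\otimes\tau_{\le k}Y$, because on $H$--fixed points this reads $Y_{hH}\simeq\lim_k(\tau_{\le k}Y)_{hH}$. Each $\tau_{\le k}Y$ is a finite extension of shifts of discrete $G$--modules $M$. Finally, $EG_+\otimes M\simeq EG_+\otimes F(EG_+,M)$ is a module over $F(EG_+,\Z)$.
\end{proof}

\begin{prop}\label{prop:orbit}
In case \textup{(II)}, suppose that $\Orb_H'$ is good for every $H\le G$. Then $\Orb_G$ is good.
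\end{prop}

\begin{proof}
All limits and colimits below are taken over the orbits $G/V$ with $V\in\E$, using $(\Orb_G)_{/(G/V)}\simeq\Orb_V$. We first check that
\[
\begin{tikzcd}
\colim\Pt(\Orb_V')\rar\dar&\colim\Pt(\Orb_V)\dar\\
\Pt(\Orb_G')\rar&\Pt(\Orb_G)
\end{tikzcd}
\]
is a pushout. At an elementary abelian group $K$, the horizontal maps are inclusions of summands. The map between the complementary summands is
\begin{equation}\label{eq:colim}
\colim\Map(BK,BV)\longrightarrow\Map(BK,BG).
\end{equation}
Its fibre over $\rho\colon K\to G$ is $\colim(G/V)^{\rho(K)}=(E\E)^{\rho(K)}$. This is contractible because $\rho(K)\in\E$.

We now apply $Q$ and use the hypothesis. It remains to show that
\begin{equation}\label{eq:pb}
\Sp_G^+\longrightarrow\big(\lim\Sp_V^+\big)\times_{\lim(\Sp_V')^+}(\Sp_G')^+
\end{equation}
is an equivalence. As in Theorem \ref{thm:square}, full faithfulness means that
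\[\map(X,EG_+\otimes Y)\to\lim\map_{\Sp_V}(X,EG_+\otimes Y)\simeq\map\big(X,F(E\E_+,EG_+\otimes Y)\big)\]
is an equivalence for all $X,Y\in\Sp_G^+$. This is Lemma \ref{lem:tate}.

An object $((A_V),B)$ of the target is an extension of the image of $B\in\widetilde{EG}\otimes\Sp_G^+$ by $((EV_+\otimes A_V),0)$. The latter is a compatible family of bounded below free spectra, that is, a bounded below object of $\lim\Sp^{BV}$. By \eqref{eq:colim} with $K=1$, this limit is $\Sp^{BG}$. So both terms lie in the image of \eqref{eq:pb}, and hence so does their extension.
\end{proof}

We can now prove the first half of the Main Theorem.

\begin{thm}\label{thm:descent}
For every base $\T$ there are symmetric monoidal equivalences
\[\Sp_\T\simeq\lim_{(K,u)}\Sp_K,\qquad\Sp_\T^+\simeq\lim_{(V,u)}\Sp_V^+,\qquad\Sp_\T^\omega\simeq\lim_{(V,u)}\Sp_V^\omega.\]
Here $K$ ranges over finite groups and $V$ over elementary abelian groups, each acting on an object $u\in\T$.
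\end{thm}

\begin{proof}
We show, in both cases (I) and (II), that a base is good if its automorphism groups have order at most $m$. We induct on $m$. For $m=0$ the base is empty.

Let $|G|\le m$. For $H\le G$, the automorphism groups in $\Orb_H'$ are Weyl groups of nontrivial subgroups, so they have order less than $m$. Thus $\Orb_H'$ is good. Then $\Orb_G$ is good, by the Yoneda lemma in case (I) and by Proposition \ref{prop:orbit} in case (II). Lemma \ref{lem:step} and a second induction, on the number of isomorphism classes of objects, complete the step.

The third equivalence follows from the second by passing to dualisable objects.
\end{proof}

\begin{rmk}
The boundedness hypothesis cannot be dropped in case (II). For $G=C_{p^2}$, Lemma \ref{lem:tate} says that $(Y_{hC_p})^{tC_p}\simeq0$. This is the Tate orbit lemma of \cite[\S I.2]{NS}, which fails for $Y=KU$. So the unbounded analogue of \eqref{eq:pb} is not fully faithful.
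\end{rmk}

\subsection{Genuine derivatives and the dictionary}

Under the equivalence $\Exc_d\simeq\Sp_{\Epi_d}$ of \cite{BHK}, the functor $\Phi^{[k]}$ is the derivative $\partial_k$. The minimal object is $[d]$, and the functor $\Sp_\T\to\Sp_{\T'}$ is $P_{d-1}$. For a $K$--set $S$ with $1\le|S|\le d$, put $\partial_S:=\Phi^{S,K}$. Quotients in $\Epi_d$ are orbit sets. So $\partial_SF$ refines the Borel spectrum $\partial_{|S|}F$, and by \eqref{eq:phi} its geometric fixed points are lower derivatives. Theorem \ref{thm:descent} now reads as follows.

\begin{cor}
A reduced $d$--excisive functor $\Sp^\omega\to\Sp$ is the same as a family of genuine spectra $\partial_S\in\Sp_K$, indexed by the $K$--sets $S$ with $1\le|S|\le d$, with coherent compatibilities under restriction along homomorphisms and coherent equivalences $\Phi^H\partial_S\simeq\partial_{S/H}$. Day convolution corresponds to the termwise tensor product. For functors with bounded below derivatives, elementary abelian groups $K$ suffice.\qed
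\end{cor}

\part{Gluing, applied}\label{part:applied}

\section{Invertible objects}\label{sec:pic}

\subsection{Recollections}

We take two classical results as input.

\begin{recollect}[Homotopy representations]\label{rec:classical}\leavevmode
\begin{enumerate}[label=(\alph*)]
\item The invertible $G$--spectra with zero dimension function are those associated with invertible modules over the Burnside ring \cite{tDP,FLM}. As $A(G)_{(p)}$ is semilocal, each of them is $p$--locally equivalent to the unit.
\item Let $P$ be a $p$--group, and let $n$ be an integer valued function on its conjugacy classes of subgroups. The following are equivalent \cite{DH}, \cite[\S III.5]{tD}, \cite{FLM}: $n$ is the dimension function of an invertible $P$--spectrum; $n(H)=\dim W^H$ for a virtual real representation $W$; and $n$ satisfies the Borel--Smith conditions.
\end{enumerate}
The Borel--Smith conditions concern subquotients $L/H$. For $L/H\cong C_p\times C_p$ they require the relation in (P2). If $Z/H\le L/H$ has prime order, they require $n(H)-n(Z)$ to be even when $L/H$ is $C_4$ or has odd prime order, and divisible by $4$ when $L/H\cong Q_8$.
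\end{recollect}

\begin{recollect}[Stable categories of lattices]\label{rec:st}
Let $\st(G)$ be the idempotent completion of $\Fun(BG,\Perf(\Z))/\Perf(\Z G)$. Before idempotent completion, its homotopy category is that of $\Z G$--lattices modulo maps which factor through projectives. Morphism groups are Tate cohomology groups, so they are killed by $|G|$.

Let $\st_p(G)$ be the corresponding category of $\Z_pG$--lattices. It is idempotent complete by the Krull--Schmidt theorem, and
\[\st(G)\longrightarrow\prod_{p\,\mid\,|G|}\st_p(G)\]
is fully faithful.

The category $(\Sp_G')^\omega$ is the idempotent completion of $\Sp_G^\omega/\Perf(\Sph[G])$ by \cite{Neeman}. So taking underlying chains induces a functor $c\colon(\Sp_G')^\omega\to\st(G)$, compatible with restriction to subgroups. This functor was introduced into the subject by Krause \cite{Krause}.
\end{recollect}

\subsection{The kernel of the dimension function}

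\begin{lem}\label{lem:kernel}
An invertible $X\in\Sp_\T$ with $\dim X=0$ is $p$--locally equivalent to $\unit$ for every prime $p$. The kernel of $\dim$ is $\Pic(A(\T))$.
\end{lem}

\begin{proof}
For the first claim, work $p$--locally and induct on the size of $\T$. Let $u$ be minimal and let $G=\Aut(u)$. Since $E\otimes X$ is connective, an equivalence $\unit\simeq X$ in $\Sp_{\T'}$ lifts to a map $f\colon\unit\to X$. By Recollections \ref{rec:classical}(a), we may identify $\Phi^{u,G}X$ with the unit. Then $\Phi^{u,G}f$ is an element of $A(G)_{(p)}$ whose marks at nontrivial subgroups are units.

If $p$ divides $|G|$, the mark at the trivial group is congruent modulo $p$ to the mark at a subgroup of order $p$, so it is a unit too. Otherwise, \eqref{eq:ff} allows us to alter the lift so that $\Phi^{u,G}f$ changes by any multiple of the free orbit. This changes the mark at the trivial group by any multiple of $|G|$, so we can make it a unit. In both cases $f$ is an equivalence on all geometric fixed points.

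By compactness, for each $p$ some multiple of $\mathrm{id}_X$ by an integer prime to $p$ factors through $\unit$. Finitely many of these integers generate the unit ideal. Hence $X$ is a retract of a finite sum of copies of $\unit$. The homotopy category of such retracts is symmetric monoidally equivalent to the category of finitely generated projective $A(\T)$--modules, and its invertible objects have dimension function zero.
\end{proof}

\subsection{Orientations and Euler classes}

\begin{lem}\label{lem:orientation}
Let $X\in\Sp_\T$ be invertible, with dimension function $n$. Then each $g\in\Aut(u)$ acts on the sphere $\Phi^uX$ with degree $w_u(g)$. Moreover, $n$ satisfies \textup{(P1)--(P3)}.
\end{lem}

\begin{proof}
Let a $p$--group $P$ act on an object $v$. By Recollections \ref{rec:classical}, $\Phi^{v,P}X$ is $p$--locally a virtual representation sphere. This gives (P2) and (P3). It also gives $n(v)\equiv n(v/P)\pmod2$ when $P$ has odd prime order.

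A linear automorphism $g$ of finite order on a real vector space $W$ has determinant $(-1)^{\dim W-\dim W^g}$. So the degree formula holds when the order of $g$ is a power of $2$. In general, $g$ has the same degree as its $2$--part $g_2$. The object $u/\langle g\rangle$ arises from $u/\langle g_2\rangle$ by successive quotients by groups of odd prime order, so $w_u(g)=w_u(g_2)$. This proves the degree formula, and (P1) follows from it.
\end{proof}

For a nontrivial $p$--subgroup $V\le G$ and $Y\in(\Sp_G')^\omega$, set
\[t_V(Y):=(b\otimes Y)^V,\qquad b:=F(EG_+,\F_p).\]
The normaliser $N_G(V)$ acts on this spectrum. If $Y=\widetilde{EG}\otimes Z$ with $Z$ compact, then $t_V(Y)\simeq(\F_p\otimes Z)^{tV}$ naturally in $Z$. Passing to the quotient and to retracts, we see that $\pi_*t_V(Y)$ is always the Tate cohomology of $V$ with coefficients in $c(Y)/p$, equivariantly for $N_G(V)$.

\begin{lem}\label{lem:euler}
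Let $p$ be odd and let $1\ne V\le G$ be an elementary abelian $p$--subgroup. Let $Y\in\Sp_G'$ be invertible. Suppose that its restriction to $\Sp_V'$ is $p$--locally equivalent to $S^W$, for a virtual real representation $W$ of dimension $m$. Put
\[e_W:=\prod_Ux_U^{(\dim W^U-\dim W^V)/2}.\]
Then $\pi_mt_V(Y)\cong\F_p$, and $g\in N_G(V)$ acts on it by $\lambda(g)^{-1}\delta(g)$. Here $g\cdot e_W=\lambda(g)e_W$, and $\delta(g)$ is the degree of $g$ on $\Phi^VY$.
\end{lem}

\begin{proof}
By the Thom isomorphism, $\pi_mt_V(Y)\cong\widehat H^0(V;\F_p)$ is spanned by a Thom class $\theta$. Consider the $N_G(V)$--equivariant map
\[t_V(Y)\longrightarrow\Phi^Vb\otimes\Phi^VY.\]
By the localisation theorem, $\pi_*\Phi^Vb$ is obtained from $H^{-*}(V;\F_p)$ by inverting the classes $x_U$, where $V^*$ is embedded in $H^2(V;\F_p)$ by the Bockstein.

Up to a nonzero scalar, the Euler class of a nontrivial irreducible real representation with kernel $U$ is $x_U$. Thom and Euler classes are multiplicative, so $e_W$ is the Euler class of $W-W^V$, again up to a scalar. Therefore $\theta$ maps to $e_W^{-1}\otimes\iota$ for a generator $\iota$ of $H_*(\Phi^VY;\F_p)$. This element is nonzero, and $g$ acts on it as stated.
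\end{proof}

\begin{cor}\label{cor:necessary}
The dimension function of an invertible object is admissible.
\end{cor}

\begin{proof}
Only (P4) remains. Let $X$ be invertible, $G=\Aut(u)$, and $Y=\widetilde{EG}\otimes\Phi^{u,G}X$. The restriction of $\Phi^{u,G}X$ to $V$ is $p$--locally a sphere $S^W$, with $m=n(u)$ and $e_W=e_V$. We have
\[\pi_mt_V(Y)=\widehat H^0\big(V;H_m(\Phi^uX;\F_p)\big).\]
By Lemma \ref{lem:orientation}, $g$ acts on this group by $w_u(g)$, and $\delta(g)=w_{u/V}(g)$. So Lemma \ref{lem:euler} gives $\lambda(g)=w_u(g)w_{u/V}(g)$.
\end{proof}

\subsection{Realisation}

We first reduce the extension problem to algebra. The next lemma is essentially due to Krause \cite{Krause}, and the cell attachments are those of Swan. For a character $w\colon G\to\{\pm1\}$, let $\Z^w$ be the corresponding lattice.

\begin{lem}\label{lem:lift}
Let $Y\in\Sp_G'$ be invertible, and suppose that $c(Y)\simeq\Sigma^m\Z^w$ in $\st(G)$. Then $Y$ lifts to an invertible $G$--spectrum with underlying spectrum $S^m$.
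\end{lem}

\begin{proof}
By Thomason's theorem \cite{Thomason} and the localisation sequence, $Y$ lifts to a compact $G$--spectrum if and only if the boundary of $[Y]$ in $K_{-1}(\Sph[G])$ vanishes. The map $K_{-1}(\Sph[G])\to K_{-1}(\Z G)$ is an isomorphism \cite[Thm.~9.53]{BGT}. It carries this class to the boundary of $[c(Y)]$, which vanishes because $c(Y)$ comes from $\Fun(BG,\Perf(\Z))$. So there is a compact lift $Z$.

We now modify $Z$ by compact free spectra, which does not change its image $Y$. Choose $k\ge m$ at least as large as the dimension of the underlying finite spectrum of $Z$. Attach finitely many free cells of dimension at most $k$ to make the underlying spectrum $k$--connective. Its homology is then a lattice $M$ concentrated in degree $k$.

The unit $Z\to F(G_+,Z)$ has compact free target, and it is injective on homology with torsion--free cokernel. Replacing $Z$ by its fibre therefore lowers $k$ by one. So we may assume that $k=m$.

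Now $M$ is stably isomorphic to $\Z^w$, so $M\oplus R\cong\Z^w\oplus R'$ for finitely generated projective modules $R$ and $R'$. Realise these by retracts $\Sph_R$ and $\Sph_{R'}$ of finite sums of copies of $G_+$. The inclusion of $R'$ is realised by a map $\Sigma^m\Sph_{R'}\to Z\oplus\Sigma^m\Sph_R$. Its cofibre is a compact lift of $Y$ with underlying spectrum $S^m$. All of its geometric fixed points are spheres, so it is invertible.
\end{proof}

The main step is to show that admissibility forces the hypothesis of this lemma.

\begin{prop}\label{prop:obstruction}
Let $n$ be admissible, let $u\in\T$ be minimal, and put $G=\Aut(u)$, $m=n(u)$ and $w=w_u$. Let $X'\in\Sp_{\T'}$ be invertible with dimension function $n|_{\T'}$, and let $Y\in\Sp_G'$ be its image. Then $c(Y)\simeq\Sigma^m\Z^w$.
\end{prop}

\begin{proof}
By Recollections \ref{rec:st}, it suffices to prove this in $\st_p(G)$ for each prime $p$ dividing $|G|$. Let $M$ be the $\Z_pG$--lattice without projective summands which represents $\Sigma^{-m}\Z^w\otimes c(Y)$. We must show that $M\cong\Z_p$. Fix a Sylow $p$--subgroup $P$, with normaliser $N$.

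\emph{Step 1: restriction to $P$.}
The function $H\mapsto n(u/H)$ on subgroups of $P$ satisfies the Borel--Smith conditions. To see this, let one of the relevant subquotients $L/H$ act on $u/H$. If the action is not faithful, the condition holds trivially. If it is faithful, the conditions for $C_p\times C_p$ and $Q_8$ are (P2) and (P3). The two parity conditions follow from (P1), because a homomorphism to $\{\pm1\}$ kills squares and elements of odd order.

So there is a virtual real representation $W$ of $P$ with $\dim W^H=n(u/H)$ for all $H\le P$. It has dimension $m$ and orientation character $w|_P$. The invertible object $Y|_P\otimes S^{-W}$ of $\Sp_P'$ has dimension function zero. By Lemma \ref{lem:kernel} for the base $\Orb_P'$, we obtain a $p$--local equivalence $Y|_P\simeq S^W$. Hence
\begin{equation}\label{eq:sylow}
M|_P\cong\Z_p\oplus(\text{free}).
\end{equation}

\emph{Step 2: reduction to a character.}
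This step is standard in the theory of endotrivial modules; compare \cite{CMN}. A lattice which is free over $P$ is projective. So \eqref{eq:sylow} shows that $M$ is indecomposable, with vertex $P$ and trivial source.

Its Green correspondent $\chi$ \cite[\S3.12]{Benson} is a summand of both $M|_N$ and $\Z_p[N/P]$. Thus $P$ acts trivially on $\chi$. By \eqref{eq:sylow}, $\chi$ has rank one and its complement in $M|_N$ is free over $P$. So $\chi$ is a character $N/P\to\Z_p^\times$ of order prime to $p$.

The Green correspondence is a bijection which matches the trivial lattices. It therefore suffices to show that $\chi$ is trivial. As its order is prime to $p$, we may check this modulo $p$. For $p=2$ there is nothing more to do.

\emph{Step 3: computation of the character.}
Let $p$ be odd, and let $V$ be the subgroup of central elements of $P$ of order dividing $p$. It is nontrivial and normal in $N$. By Step 2,
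\[\chi/p\cong\widehat H^0(V;M/p)\cong\Z^w\otimes\pi_mt_V(Y)\]
as $N$--modules. By Step 1, Lemma \ref{lem:euler} applies with the representation $W|_V$, whose Euler class is $e_V$. Lemma \ref{lem:orientation}, applied to $X'$, gives $\delta(g)=w_{u/V}(g)$. So $g\in N$ acts on $\chi/p$ by
\[w_u(g)\,\lambda(g)^{-1}\,w_{u/V}(g),\]
which equals $1$ by (P4).
\end{proof}

We can now prove the second half of the Main Theorem.

\begin{thm}\label{thm:pic}
For every base $\T$, the dimension function induces a split exact sequence
\[0\to\Pic(A(\T))\to\Pic(\Sp_\T)\to\Adm(\T)\to0.\]
\end{thm}

\begin{proof}
By Lemma \ref{lem:kernel} and Corollary \ref{cor:necessary}, it remains to realise an admissible function $n$. We induct on the size of $\T$. Let $u$ be minimal and let $G=\Aut(u)$. The restriction of $n$ to $\T'$ is admissible, so it is realised by some $X'$.

By Proposition \ref{prop:obstruction} and Lemma \ref{lem:lift}, the image of $X'$ in $\Sp_G'$ lifts to an invertible $G$--spectrum with underlying spectrum $S^{n(u)}$. Theorem \ref{thm:square} glues this lift to $X'$, giving an invertible object with dimension function $n$. The sequence splits because $\Adm(\T)$ is free abelian.
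\end{proof}

\begin{example}
Condition (P4) is needed for noncyclic $V$. Let $G=\F_9\rtimes C_4$, with $C_4\le\F_9^\times$. Let $n(G/H)$ be $1$ if $H$ is conjugate to $C_4$, and $0$ otherwise. Conditions (P1)--(P3) hold, and so does (P4) for every $V$ of order $3$. But for $u=G/1$ and $V=\F_9$ we have $e_V=1$, whereas $w_u(g)w_{u/V}(g)=-1$ for $g$ of order $4$. So $n$ is not a dimension function.
\end{example}

\section{Applications}\label{sec:apps}

\subsection{Application: invertible excisive functors}

Write $\unit_d=P_d\Sigma^\infty\Omega^\infty$ for the unit of $\Exc_d$, and $A(d)=A(\Epi_d)$ for the Goodwillie--Burnside ring. For $a,b\in\Z$, the functor $\Sigma^a\circ\unit_d\circ\Sigma^b$ is invertible, with dimension function $k\mapsto a+bk$; see \cite[\S5.4]{BHK}.

\begin{cor}\label{cor:picexc}
The dimension functions of invertible $d$--excisive functors are:
\begin{enumerate}
\item all functions, if $d\le2$;
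\item those with $n(1)-2n(2)+n(3)\equiv0\pmod4$, if $d=3$;
\item the affine functions, if $d\ge4$.
\end{enumerate}
The torsion subgroup of $\Pic(\Exc_d)$ has order $\prod_{k=3}^d\frac12\varphi(k!)$.
\end{cor}

\begin{proof}
For $d\le2$ the conditions are vacuous. For $d=3$, (P1) says that $n(3)-n(1)$ is even. Condition (P4), for a transposition acting on $C_3$, says that
\[\tfrac12\big(n(3)-n(1)\big)\equiv n(3)-n(2)\pmod2.\]
Together these give (2).

Let $d\ge4$. For $4\le k\le d$, condition (P2) for $\langle(12),(34)\rangle\le\Sigma_k$ gives
\[n(k)-2n(k-1)+n(k-2)=0.\]
For the transitive Klein group in $\Sigma_4$, it gives $n(4)-n(1)=3(n(2)-n(1))$. These relations force $n$ to be affine, and every affine function is realised above.

For the torsion subgroup, note that the kernel of the surjection $A(d)\to A(d-1)$ is spanned by $[d]$, whose mark at $[d]$ is $d!$. So $A(d)\cong A(d-1)\times_{\Z/d!}\Z$. Milnor's sequence for this square is
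\[1\to A(d)^\times\to A(d-1)^\times\times\{\pm1\}\to(\Z/d!)^\times\to\Pic A(d)\to\Pic A(d-1)\to0.\]
For $d\ge2$, the categorical dimensions of the functors $\Sigma^a\circ\unit_d\circ\Sigma^b$ give four units of $A(d)$, with marks $(-1)^{a+bk}$. For $d=2$ these are all the units, and $\Pic A(2)=0$.

Let $d\ge3$, and suppose that $A(d-1)$ has only these four units. They lift to $A(d)$, so the image in $(\Z/d!)^\times$ is $\{\pm1\}$. Hence $A(d)$ also has exactly four units, and $|\Pic A(d)|=\frac12\varphi(d!)\,|\Pic A(d-1)|$.
\end{proof}

For instance, there is an invertible cubic functor with derivatives $S^0,S^0,S^4$. It is not the cubic approximation of any invertible quartic functor.

\subsection{Application: a thick subcategory theorem}

In this subsection everything is $p$--local. We use the following theorem of Burklund--Hausmann--Levy--Meier \cite[Thm.~1.3]{BHLM}; see also \cite{OpenAI}. A function $f$ on the conjugacy classes of subgroups of a finite group $G$ is the type function of a compact $G$--spectrum if and only if $f(H)\le f(L)+1$ whenever $H\trianglelefteq L$ and $L/H$ is a cyclic $p$--group.

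\begin{thm}\label{thm:thick}
Let $\T$ be a base.
\begin{enumerate}
\item A compact object $X$ lies in the thick tensor ideal $\langle Y\rangle$ generated by a compact object $Y$ if and only if $\type X\ge\type Y$.
\item A function $f$ is the type function of a compact object if and only if $f(u)\le f(u/C)+1$ for all $u$ and all cyclic $p$--subgroups $C\le\Aut(u)$.
\end{enumerate}
\end{thm}

\begin{proof}
A jointly conservative family of geometric functors is jointly surjective on Balmer spectra \cite{BCHS}. So every prime of $\Sp_\T^\omega$ is pulled back along some $\Phi^u$ from one of the Hopkins--Smith primes \cite{HS}. By rigidity every thick tensor ideal is an intersection of primes, and (1) follows.

The necessity in (2) follows by applying $\Phi^{u,C}$. For sufficiency, we induct on the size of $\T$. Let $u$ be minimal, let $G=\Aut(u)$, and let $X'$ realise $f|_{\T'}$. By Construction \ref{cons:quotients}, the function $H\mapsto f(u/H)$ satisfies the condition of \cite{BHLM}. So it is realised by a compact $G$--spectrum $Y$. By (1), the images of $X'$ and $Y$ in $\Sp_G'$ generate the same thick tensor ideal.

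The localising ideal generated by the image of $Y$ is the quotient of the localising ideal generated by $Y$ by the one generated by $Y\otimes G_+$. By the Neeman--Thomason theorem \cite{Neeman}, the image of $X'\oplus\Sigma X'$ therefore lifts to an object of $\langle Y\rangle$.

Theorem \ref{thm:square} glues this lift to $X'\oplus\Sigma X'$. The result is compact, with type $f$ on $\T'$ and type at least $f(u)$ at $u$. Adding $\Sph[u]\otimes F$, for a finite spectrum $F$ of type $f(u)$, realises $f$.
\end{proof}

The orbits of a cyclic $p$--group can have arbitrary $p$--power sizes. So for $\Exc_d$ the condition says that $f(k)\le f(l)+1$ whenever $k$ is a sum of $l$ powers of $p$, in agreement with \cite{ABHS}. For the subdiagonal functors, with base $(\Epi_d)_{/[r]}$, it says that
\[f(k_1,\dots,k_r)\le f(l_1,\dots,l_r)+1\]
whenever each $k_i$ is a sum of $l_i$ powers of $p$.

\subsection{Application: the Segal conjecture in calculus}

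Write $\Gamma^d(X)=(X^{\otimes d})^{h\Sigma_d}$. By Theorem \ref{thm:square}, the categories $\Exc_d$ and $\Sp_{\Sigma_d}$ share their Borel part. However, calculus identifies all subgroups of $\Sigma_d$ having the same number of orbits. This suggests that \eqref{eq:segal} should fail once there are several ways for a $p$--group to merge points, and this is what happens.

\begin{prop}\label{prop:segal}
The map \eqref{eq:segal} is a $p$--adic equivalence if and only if $d\le p$.
\end{prop}

\begin{proof}
The case $d=p$ is \cite[Thm.~E]{BHK}.

Let $d<p$. Then $\epsilon=[d]/d!$ is an idempotent of $A(d)_{(p)}$, and $1-\epsilon$ generates $I(d)_{(p)}$. Modulo $p$, the source is thus the $d$--homogeneous summand $\epsilon\unit_d/p$. The functor $\Gamma^d/p$ is also $d$--homogeneous, since $p\nmid d!$. The map is an equivalence on $\partial_d$, so it is an equivalence modulo $p$.

Let $d>p$ and put $k=d-p+1\ge2$. The finite ring $A(d)/p^2$ acts on $\unit_d/p$. It splits this object into summands on each of which $I(d)$ acts either nilpotently or as the unit ideal. So, modulo $p$, the source of \eqref{eq:segal} is a summand of $\unit_d/p$, and its $k$--th derivative is a summand of $\Sph/p$.

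The $k$--th cross--effect of $\Gamma^d$ contains the $k$ summands
\[X_1\otimes\dots\otimes\Gamma^p(X_i)\otimes\dots\otimes X_k\qquad(1\le i\le k).\]
By \cite[\S5.4]{BHK} we have $\partial_1\Gamma^p/p\simeq\Sph/p$. So $\partial_k\Gamma^d/p$ contains $(\Sph/p)^{\oplus k}$ as a summand, and \eqref{eq:segal} is not an equivalence modulo $p$.
\end{proof}

\begin{thebibliography}{BHLM26}

\bibitem[ABHS25]{ABHS} G.~Arone, T.~Barthel, D.~Heard and B.~Sanders, \emph{The spectrum of excisive functors}, Invent. Math. 241 (2025), 363--464.

\bibitem[AC15]{AC} G.~Arone and M.~Ching, \emph{A classification of Taylor towers of functors of spaces and spectra}, Adv. Math. 272 (2015), 471--552.

\bibitem[AMR24]{AMR} D.~Ayala, A.~Mazel-Gee and N.~Rozenblyum, \emph{Stratified noncommutative geometry}, Mem. Amer. Math. Soc. 297 (2024).

\bibitem[BG25]{BG} P.~Balmer and M.~Gallauer, \emph{The geometry of permutation modules}, Invent. Math. 241 (2025).

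\bibitem[BCHS24]{BCHS} T.~Barthel, N.~Castellana, D.~Heard and B.~Sanders, \emph{On surjectivity in tensor triangular geometry}, Math. Z. 308 (2024).

\bibitem[BHK26]{BHK} T.~Barthel, K.~Hilman and N.~Konovalov, \emph{On the universality of multiexcisive functors}, arXiv:2604.02232.

\bibitem[Bau89]{Bauer} S.~Bauer, \emph{A linearity theorem for group actions on spheres with applications to homotopy representations}, Comment. Math. Helv. 64 (1989).

\bibitem[Ben91]{Benson} D.~J.~Benson, \emph{Representations and cohomology I}, Cambridge University Press, 1991.

\bibitem[BGT13]{BGT} A.~Blumberg, D.~Gepner and G.~Tabuada, \emph{A universal characterization of higher algebraic $K$-theory}, Geom. Topol. 17 (2013), 733--838.

\bibitem[BHLM26]{BHLM} R.~Burklund, M.~Hausmann, I.~Levy and L.~Meier, \emph{Periodicity in $G$-spectra}, arXiv:2612.04707.

\bibitem[Car00]{Carlson} J.~F.~Carlson, \emph{Cohomology and induction from elementary abelian $p$-subgroups}, Q. J. Math. 51 (2000), 169--181.

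\bibitem[CMN06]{CMN} J.~F.~Carlson, N.~Mazza and D.~Nakano, \emph{Endotrivial modules for finite groups of Lie type}, J. Reine Angew. Math. 595 (2006).

\bibitem[Car84]{Carlsson} G.~Carlsson, \emph{Equivariant stable homotopy and Segal's Burnside ring conjecture}, Ann. of Math. 120 (1984), 189--224.

\bibitem[tD87]{tD} T.~tom Dieck, \emph{Transformation groups}, de Gruyter, 1987.

\bibitem[tDP82]{tDP} T.~tom Dieck and T.~Petrie, \emph{Homotopy representations of finite groups}, Publ. Math. IH\'ES 56 (1982), 129--169.

\bibitem[DH81]{DH} R.~Dotzel and G.~Hamrick, \emph{$p$-group actions on homology spheres}, Invent. Math. 62 (1981), 437--442.

\bibitem[FLM01]{FLM} H.~Fausk, L.~G.~Lewis and J.~P.~May, \emph{The Picard group of equivariant stable homotopy theory}, Adv. Math. 163 (2001), 17--33.

\bibitem[Gla15]{GlaStrat} S.~Glasman, \emph{Stratified categories, geometric fixed points and a generalized Arone--Ching theorem}, arXiv:1507.01976.

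\bibitem[Gla16]{GlaMackey} S.~Glasman, \emph{Goodwillie calculus and Mackey functors}, arXiv:1610.03127.

\bibitem[HS98]{HS} M.~Hopkins and J.~Smith, \emph{Nilpotence and stable homotopy theory II}, Ann. of Math. 148 (1998), 1--49.

\bibitem[Kra20]{Krause} A.~Krause, \emph{The Picard group in equivariant homotopy theory via stable module categories}, arXiv:2008.05551.

\bibitem[MNN19]{MNN} A.~Mathew, N.~Naumann and J.~Noel, \emph{Derived induction and restriction theory}, Geom. Topol. 23 (2019), 541--636.

\bibitem[Nee92]{Neeman} A.~Neeman, \emph{The connection between the $K$-theory localization theorem of Thomason, Trobaugh and Yao and the smashing subcategories of Bousfield and Ravenel}, Ann. Sci. \'Ec. Norm. Sup\'er. 25 (1992), 547--566.

\bibitem[NS18]{NS} T.~Nikolaus and P.~Scholze, \emph{On topological cyclic homology}, Acta Math. 221 (2018), 203--409.

\bibitem[Ope26]{OpenAI} OpenAI, \emph{Cyclic length and chromatic fixed-point loss}, preprint, 2026, \texttt{github.com/openai/math}.

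\bibitem[Tho97]{Thomason} R.~W.~Thomason, \emph{The classification of triangulated subcategories}, Compositio Math. 105 (1997), 1--27.

\bibitem[Yua23]{Yuan} A.~Yuan, \emph{Integral models for spaces via the higher Frobenius}, J. Amer. Math. Soc. 36 (2023), 107--175.

\end{thebibliography}

\end{document}
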